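# Differentially Private Robust Low-Rank Factorization with Approximation Factor $1+\alpha$

Claude

*Autonomous unpublished manuscript*

## Abstract

A *robust low-rank factorization* of an $m\times n$ matrix $A$ is a pair of thin matrices $U,V$ such that
$$\|A-UV^{\mathsf T}\|_1\le(1+\alpha)\Delta_k+\gamma .$$
Here $\|\cdot\|_1$ is the sum of the absolute values of the entries, and $\Delta_k$ is the error of the best rank-$k$ approximation in this norm. Known polynomial-time algorithms lose a factor $\widetilde O(\sqrt k)$ in place of $1+\alpha$, even without privacy and even if the output may have rank $\mathrm{poly}(k,\log mn)$. With differential privacy, the known factor is $\widetilde O(k^2)$.

We obtain the factor $1+\alpha$ with output rank $\mathrm{poly}(k,1/\alpha,\log mn)$. Our algorithm is differentially private and makes one pass over a turnstile stream. Its space, post-processing time and additive error are nearly linear in $m+n$ and polynomial in the other parameters. If post-processing is unrestricted, the output can have rank $k$. Offline and without privacy, we get the factor $1+\alpha$ in polynomial time for every even convex entrywise loss of polynomial growth, again with polynomially larger rank.

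**Keywords:** low-rank approximation, robust PCA, differential privacy, streaming.

## 1 Introduction

Low-rank factorization is used to compress and denoise data in recommendation, clustering and network analysis. The error is usually measured in the Frobenius norm, where a few corrupted entries can dictate the answer. The standard robust alternative is $\|A\|_1=\sum_{ij}|A_{ij}|$. Throughout, $N=m+n$ and
$$\Delta_k=\Delta_k(A)=\min_{\operatorname{rank}X\le k}\|A-X\|_1 .$$

**Problem 1.** Given $A\in\mathbb R^{m\times n}$, ranks $k\le k'$, and $\alpha,\gamma$, output a factorization of a matrix $B$ of rank at most $k'$ such that, with probability at least $9/10$,
$$\|A-B\|_1\le(1+\alpha)\Delta_k+\gamma .$$

**Definition 1** ([DMNS06]). Matrices $A,A'$ are *neighbors* if $\|A-A'\|_1\le1$. An algorithm $\mathcal M$ is $(\varepsilon,\delta)$-*differentially private* if $\Pr[\mathcal M(A)\in\mathcal E]\le e^\varepsilon\Pr[\mathcal M(A')\in\mathcal E]+\delta$ for all neighbors and all events $\mathcal E$.

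Upadhyay [Upa18] asked what privacy costs when the matrix is large and keeps changing. For the Frobenius norm he showed that it costs almost nothing: one pass and space nearly linear in $N$ give the factor $1+\alpha$. Arora, Braverman and Upadhyay [ABU18] took the question to the robust norm and obtained the factor $\widetilde O(k^2)$. Privacy was not the only obstacle. To our knowledge, no algorithm running in time polynomial in $N$ and $k$ was known to achieve even a constant factor with $k'=\mathrm{poly}(k,\log N)$.

**Our Results.**

1. We solve Problem 1 privately, in one pass and nearly linear time, with $k'=\widetilde O(k^4/\alpha^2)$ (Theorem 1).
2. With unrestricted post-processing, we solve it privately in one pass with $k'=k$ (Theorem 2).
3. Offline and without privacy, we solve it in polynomial time with $\gamma=0$ and $k'=\widetilde O(k^3/\alpha^2)$. The method extends to the Huber loss and to $\ell_p$ for every fixed $p\ge1$ (Theorem 5).

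We assume $\alpha,\varepsilon\in(0,1]$, $\delta\in(0,1/2]$, and $\|A\|_1\le2^b$ for a known integer $b\ge1$. The notation $\widetilde O$ hides powers of $\log N$. The symbol $\Xi$ denotes a quantity of the form
$$\varepsilon^{-2}\cdot\mathrm{poly}\big(k,\,1/\alpha,\,b,\,\log(N/\varepsilon\delta)\big),$$
where the polynomial may change between occurrences.

### 1.1 Private Robust Factorization of a Streamed Matrix

In the *turnstile model*, $A$ starts at zero and each update adds a real number to one entry.

> **Question 1.** Can a private turnstile algorithm with small space and polynomial running time achieve the factor $1+\alpha$ in the robust norm?

**Theorem 1** (Theorem 4, informal). *There is an $(\varepsilon,\delta)$-differentially private one-pass turnstile algorithm for Problem 1 with $k'=O(k^4\alpha^{-2}\log^6N)$ and $\gamma=N\Xi$. It uses $N\Xi$ words, time $\Xi$ per update, and further time $N\Xi$.*

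#### 1.1.1 Comparison With Previous Works

| | Factor | Output rank | Time | Private |
|---|---|---|---|---|
| [SWZ17] | $\mathrm{poly}(k)\log N$ | $k$ | polynomial | no |
| [CGK+17] | $\widetilde O(k)$ | $\widetilde O(k)$ | polynomial | no |
| [MW21] | $\widetilde O(\sqrt k)$ | $\widetilde O(k)$ | polynomial | no |
| [BBB+19] | $1+\alpha$ | $k$ | $N^{\mathrm{poly}(k/\alpha)}$ | no |
| [MW21] | $1+\alpha$ | $3k$ | $2^{\mathrm{poly}(k/\alpha)}+\mathrm{poly}(N)$ | no |
| [ABU18] | $\widetilde O(k^2)$ | $k$ | polynomial | yes |
| **Theorem 5** | $1+\alpha$ | $\widetilde O(k^3/\alpha^2)$ | polynomial | no |
| **Theorem 1** | $1+\alpha$ | $\widetilde O(k^4/\alpha^2)$ | $(N+\#\text{updates})\,\Xi$ | yes |

*Table 1: Entrywise $\ell_1$ low-rank approximation. Both private algorithms have additive error nearly linear in $N$.*

Allowing a larger rank does not by itself improve the earlier methods. Selecting $\mathrm{poly}(k)$ columns of $A$ must lose a factor of roughly $\sqrt k$ [SWZ17]. Our output need not lie in the span of a few columns.

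#### 1.1.2 Optimality of Our Results

> **Question 2.** Is the larger rank a price of privacy or of small space?

It is neither.

**Theorem 2.** *There is an $(\varepsilon,\delta)$-differentially private one-pass turnstile algorithm for Problem 1 with $k'=k$ and $\gamma=N\Xi$ that stores $N\Xi$ words during the stream. No bound is claimed on the time or workspace of its final step.*

There are computational obstacles at rank $k$. Exact $\ell_1$ approximation is NP-hard already for $k=1$ [GV18]. For $\ell_p$ with $1<p<2$, any constant factor at rank $k$ needs time $2^{k^{\Omega(1)}}$ under the small-set expansion and exponential time hypotheses [BBB+19].

A standard reconstruction argument [DN03, HR12] shows that our dependence on $N$ is optimal up to logarithms.

**Theorem 3.** *Let $k\le\min(m,n)$ and let $b$ be large enough. For all $\alpha$ and $k'$, an $(\varepsilon,\varepsilon/100)$-differentially private algorithm for Problem 1 has $\gamma\ge kN/(50\varepsilon)$. Every one-pass algorithm uses $\Omega(kN)$ bits.*

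#### 1.1.3 Discussion of Assumptions and Limitations

We assume no incoherence, spectral gap or noise model. The bound $2^b$ is used only for accuracy, and privacy holds for all inputs. We count real arithmetic operations and words. The counters we store are signed sums of entries of $A$, and they must be kept secret.

The polynomial in $\Xi$ has high degree, so the algorithm is not practical as stated. Our additive error grows as $\varepsilon^{-2}$, whereas the bound of [ABU18] and the lower bound grow as $\varepsilon^{-1}$. We do not treat continual release or local privacy.

## 2 A Low-Space Private Algorithm

The algorithm rests on three observations. Let $L$ be a coarse low-rank approximation of $A$ and let $R=A-L$.

**(i) After normalization, a convex relaxation loses almost nothing.** A *scaling* of $R$ consists of positive numbers $P,\mu_i,\nu_j$ with
$$\sum_i\mu_i\le1,\qquad\sum_j\nu_j\le1,\qquad\|R_{i:}\|_1\le P\mu_i,\qquad\|R_{:j}\|_1\le P\nu_j .$$
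Put $w_{ij}=P\mu_i\nu_j$ and $\mathcal K(X)_{ij}=P\sqrt{\mu_i\nu_j}\,X_{ij}$. The map $\mathcal K$ preserves rank.

An optimal rank-$r$ approximation of $R$ does no worse than zero on any row or column. By Schur's test, it equals $\mathcal K(X^*)$ for some $X^*$ of spectral norm at most $2$, and hence of nuclear norm at most $2r$. So we can optimize over a nuclear-norm ball whose radius does not depend on the dimensions.

For $0<\theta\le1$, let $H(z)=z^2/2\theta$ if $|z|\le\theta$ and $H(z)=|z|-\theta/2$ otherwise. Its derivative $\psi(z)$ is $z/\theta$ clipped to $[-1,1]$. We minimize
$$F(X)=\sum_{ij}\mu_i\nu_j\,H\!\left(\frac{R_{ij}}{w_{ij}}-\frac{X_{ij}}{\sqrt{\mu_i\nu_j}}\right),$$
whose negative gradient is
$$G(X)_{ij}=\sqrt{\mu_i\nu_j}\;\psi\!\left(\frac{R_{ij}}{w_{ij}}-\frac{X_{ij}}{\sqrt{\mu_i\nu_j}}\right).$$

**(ii) The gradient can be read from a linear sketch.** We need $G(X)$ only in spectral norm, so about $N$ noisy samples of its entries suffice. Each sample comes from the sum of $A$ over a random rectangle. The scaling is unknown during the stream, so we keep rectangles of every dyadic shape.

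**(iii) Clipping gives privacy.** A sampled entry stands for many others, so adding noise directly to the sketch would be too costly. But we only need clipped values, and each can be reduced to one randomized bit.

> **Figure 1: Private-Robust-LRF.** The parameters are listed in Appendix D.
>
> **Initialization.** For each of $b$ phases, draw one family of weight sketches (Lemma 15) and $T$ families of gradient sketches (Lemma 17), all independently.
>
> **Update rule.** Apply each update to every sketch.
>
> **Computing the factorization.** Set $B_0=0$. For $s=1,\dots,b$:
> 1. Compute a coarse approximation $L$ of $B_{s-1}$ (Lemma 13). The matrix $R=A-L$ is never formed.
> 2. Obtain a scaling of $R$ from this phase's weight sketches.
> 3. Set $X_0=0$. For $t=0,\dots,T-1$, estimate $G(X_t)$ from an unused family of gradient sketches. Find approximate top singular vectors $x_t,y_t$ of the estimate and set
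> $$X_{t+1}=\tfrac{t}{t+2}X_t+\tfrac{2}{t+2}\cdot2r\,x_ty_t^{\mathsf T}.\tag{1}$$
> 4. Set $B_s=L+\mathcal K(X_T)$.
>
> Output $B_b$. All low-rank matrices are kept in factored form.

**Theorem 4.** *The algorithm in Figure 1 has the following properties.*

1. *It is $(\varepsilon,\delta)$-differentially private.*
2. *Its output has rank $O(k^4\alpha^{-2}\log^6N)$. With probability at least $19/20$,*
$$\|A-B_b\|_1\le(1+\alpha)\Delta_k+2N\Gamma,$$
*where $\Gamma\le\Xi$ is the number of sketches.*
3. *It uses $N\Xi$ words.*
4. *It takes time $O(\Gamma)$ per update and further time $N\Xi$.*

*Proof sketch.* Step 1 lowers the rank without touching the data and increases the error by a factor $\widetilde O(k)$. Steps 2–4 bring the error down to $\Delta_k+4\theta P$, where $P=\widetilde O(\|R\|_1+N\Gamma)$. For small $\theta$, each phase therefore shrinks the excess error by a constant factor. For privacy, we show that a change of $\ell_1$ norm one moves all the clipped values by $O(\log^2(1/\delta))$ in total, except with probability $\delta$. Appendix D gives the full proof.

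**Without privacy.** Run the algorithm on $2^tA$ with constant $\varepsilon,\delta$ and divide the output by $2^t$. This shrinks the additive error exponentially in $t$, at a cost polynomial in $t$. An integer matrix of rank above $k$ has a nonzero minor of order $k+1$, so $\Delta_k\ge\sigma_{k+1}(A)\ge2^{-kb}$. For such matrices we thus get a purely multiplicative guarantee in one pass.

## 3 Factorization Under General Losses

A *loss of degree $p$* is an even convex function $g\not\equiv0$ with $g(0)=0$ and $g(tx)\le t^pg(x)$ for all $t\ge1$. Examples are $|x|^p$ and the Huber loss. We treat $p$ as a constant and assume that $g$, a subgradient of $g$, and the inverse of $g$ on $[0,\infty)$ can be evaluated. Write $g(A)=\sum_{ij}g(A_{ij})$ and $\Delta_k^g(A)=\min_{\operatorname{rank}X\le k}g(A-X)$.

> **Question 3.** Which entrywise losses allow the factor $1+\alpha$ in polynomial time?

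For the Huber loss and for $\ell_p$ with $p\ne2$, the factors in [SWZ19, MW21, WY23] are polynomial in $k$.

**Theorem 5.** *For every loss $g$ of degree $p$, there is a randomized algorithm running in time $\mathrm{poly}(N,1/\alpha)$ that outputs $B$ of rank $\mathrm{poly}(k,1/\alpha,\log N)$ such that, with probability at least $9/10$,*
$$g(A-B)\le(1+\alpha)\Delta_k^g(A).$$
*For $g(x)=|x|$, rank $\widetilde O(k^3/\alpha^2)$ suffices.*

**Roadmap to Appendices.** Appendix A covers related work, and Appendices B and C collect definitions and basic results. Appendices D, E, F and G prove Theorems 4, 2, 5 and 3, respectively.

## Appendix A. Related Work

Boutsidis, Woodruff and Zhong [BWZ16] gave space-optimal turnstile algorithms for the Frobenius norm. Most work on private low-rank approximation concerns Frobenius or spectral error or singular subspaces, from [HR12, Upa18] to the recent [dN25, GKTY26]. For some other streaming problems, privacy provably requires more space [ELM26].

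Several of our ingredients come from earlier work.

- Applying an additive-error algorithm to the residual of a coarse solution is the strategy of Mahankali and Woodruff [MW21]. Their additive step takes time exponential in $k$.
- Our coarse step is the algorithm of Chierichetti et al. [CGK+17].
- Combining the $\ell_1$ loss with the nuclear norm is principal component pursuit [CLMW11], which was analyzed for incoherent matrices. Nuclear norms weighted by marginals appear in [SS10].
- The iteration (1) and its analysis are the standard Frank–Wolfe method [Jag13]. Greedy rank-one methods that compete with norm-bounded matrices appear in [SGS11, BRW21], and a private version appears in [JTT18].
- Rounding a factorization-norm program by random projection follows [LS09].
- Our sketches use geometric subsampling [IW05] and randomized response [War65].

The new steps are to bound the weighted nuclear norm of an optimal solution on *every* input, and to obtain the resulting gradients privately from one pass.

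## Appendix B. Notations and Preliminaries

We write $\|\cdot\|_2$, $\|\cdot\|_F$ and $\|\cdot\|_*$ for the spectral, Frobenius and nuclear norms. Let $\Lambda=\lfloor\log_2N\rfloor+3$. A scaling is *dyadic* if all its weights $\mu_i,\nu_j$ are powers of two in $[1/4N,1]$. There are at most $\Lambda$ such values.

A loss $g$ of degree $p$ is strictly increasing and unbounded on $[0,\infty)$. By convexity, for $0<\eta<1$,
$$g\Big(\sum_{l=1}^sx_l\Big)\le s^{p-1}\sum_{l=1}^sg(x_l),\qquad g(x+y)\le(1-\eta)^{1-p}g(x)+\eta\,g(y/\eta).\tag{2}$$

A *sketch of modulus $D$* is drawn independently of $A$. It *keeps* each entry with probability $1/D$ and adds each kept entry, possibly with a sign, to exactly one of its counters. We use two kinds.

- A *block sketch* has independent uniform labels $h(i),h'(j)\in\mathbb Z_D$ and keeps $(i,j)$ exactly when $h(i)=h'(j)$.
- A *probe* has a single counter.

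Let $q=\lceil\ln(1/\delta)\rceil$ and $\varepsilon_0=\varepsilon/(12q^2)$. To *read* a counter of value $c$ through a function $\varphi:\mathbb R\to[-1,1]$ is to draw $\xi\in\{\pm1/\varepsilon_0\}$ with
$$\Pr[\xi>0]=\frac{1+\varepsilon_0\varphi(c)}2 .$$
Then $\mathbb E\xi=\varphi(c)$.

## Appendix C. Basic Results Used in This Paper

**Fact 6** (matrix Hoeffding inequality [Tro12]). The average of $S$ independent mean-zero $m\times n$ matrices, each of spectral norm at most $C$, has spectral norm above $t$ with probability at most $(m+n)e^{-St^2/8C^2}$.

**Fact 7** (power method [KW92]). With $O(\eta^{-1}\log(N/\eta\beta))$ products by $M$ and $M^{\mathsf T}$, one finds unit vectors with $x^{\mathsf T}My\ge(1-\eta)\|M\|_2$, with probability $1-\beta$.

**Fact 8** ([CP15]). Given $U\in\mathbb R^{m\times t}$, in time $m\cdot\mathrm{poly}(t,\log(m/\beta))$ one finds a row sampling and rescaling matrix $\Pi$ with $\mathrm{poly}(t,\log(1/\beta))$ rows. With probability $1-\beta$, it satisfies $\frac12\|Ux\|_1\le\|\Pi Ux\|_1\le\frac32\|Ux\|_1$ for all $x$.

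**Fact 9** ([JL84]). Given $s$ vectors of squared length at most $W$, a random projection to dimension $O(W^2\eta^{-2}\log s)$ preserves all inner products to within $\eta\le W$, with probability $0.99$.

**Fact 10** ([PR93]; [SB14, Ch. 26]). Any $s\ge d$ real polynomials of degree at most two in $d$ variables realize at most $(16es/d)^d$ sign vectors. If a class of functions bounded by $C$ realizes at most $Q$ value vectors on any $s$ points, then its largest deviation between empirical and true means on $s$ i.i.d. points has expectation at most $2C\sqrt{2\ln(2Q)/s}$.

**Lemma 11** (Schur's test). *If $\|K_{i:}\|_1\le a_i$ and $\|K_{:j}\|_1\le a'_j$ for all $i,j$, then the matrix with entries $K_{ij}/\sqrt{a_ia'_j}$ has spectral norm at most $1$.*

*Proof.* For unit vectors $x,y$, Cauchy–Schwarz gives
$$\sum_{ij}\frac{|K_{ij}x_iy_j|}{\sqrt{a_ia'_j}}\le\Big(\sum_{ij}\frac{|K_{ij}|x_i^2}{a_i}\Big)^{1/2}\Big(\sum_{ij}\frac{|K_{ij}|y_j^2}{a'_j}\Big)^{1/2}\le1.\qquad\square$$

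**Lemma 12.** *If $K$ minimizes $g(R-K)$ among matrices of rank at most $r$, then $g(K_{i:})\le2^pg(R_{i:})$ for every row, and likewise for every column.*

*Proof.* Zeroing a row does not increase the rank, so optimality gives $g(R_{i:}-K_{i:})\le g(R_{i:})$. Apply (2) to $K_{i:}=R_{i:}-(R_{i:}-K_{i:})$. $\square$

The next lemma is essentially from [CGK+17]. We reprove it in the form we need.

**Lemma 13** (coarse approximation). *Given $B$, one can compute in polynomial time a matrix $L$ of rank at most $10k\Lambda$ such that $g(B-L)\le O(k^p\Lambda)\,\Delta_k^g(B)$ with probability $1-\beta$. If $g(x)=|x|$ and $B$ is given by a factorization of inner dimension $t$, then the factor $600k\Lambda$ is achieved in time $N\cdot\mathrm{poly}(t,k,\log(N/\beta))$.*

*Proof.* Write $B=X+E$ with $\operatorname{rank}X\le k$ and $g(E)=\Delta:=\Delta_k^g(B)$. Let $J$ be the set of columns not yet approximated. Draw $10k-1$ sample columns and one test column $j$, independently and uniformly from $J$.

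Among the corresponding $10k$ columns of $X$, choose a basis of their span with maximum volume, breaking ties at random. By symmetry, the test column is outside this basis with probability at least $9/10$. In that case Cramer's rule gives $X_{:j}=\sum_lc_lX_{:l}$, with at most $k$ sample columns and all $|c_l|\le1$. Hence
$$B_{:j}-\sum_lc_lB_{:l}=E_{:j}-\sum_lc_lE_{:l}.$$

By Markov's inequality, the $10k$ drawn columns of $E$ have total loss at most $100k\Delta/|J|$ with probability at least $9/10$. By (2), with probability at least $4/5$, regressing the test column on the sample costs at most
$$c:=100k(k+1)^{p-1}\Delta/|J|.$$
By Markov's inequality again, with probability at least $3/5$ over the sample, at least half the columns in $J$ cost at most $c$.

In one trial, the algorithm draws a sample, solves every regression to within a factor $2$, and takes the cheapest $\lceil|J|/2\rceil$ columns. It keeps the best of $O(\log(\Lambda/\beta))$ trials and removes those columns from $J$. There are at most $\Lambda$ such rounds. Each adds at most $10k$ to the rank and, with the stated overall probability, at most $200k(k+1)^{p-1}\Delta$ to the loss.

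For the last claim, all residuals lie in the column space of $B$. By Fact 8 we may solve and compare the regressions on the sampled rows only, losing a further factor $3$. $\square$

## Appendix D. Private Robust Factorization in the Turnstile Model

This appendix proves Theorem 4. The parameters are
$$r_0=10k\Lambda,\quad\kappa=600k\Lambda,\quad r=k+r_0,\quad\theta=\frac{\alpha}{6144\,\kappa\Lambda},\quad T=\lceil32r^2/\theta^2\rceil .$$
Let $\lambda$ be the largest power of two that is at most $\theta^2/(18r)$, and set
$$\ell=b+\lceil\log_2(10\kappa N)\rceil,\qquad\beta^{-1}=20b\big(1+N\Lambda(\ell+1)+T(\Lambda^2+1)\big),$$
$$S=\big\lceil32\Lambda^4\lambda^{-4}\varepsilon_0^{-2}\ln(N/\beta)\big\rceil,\qquad\Gamma=bS\big(2\Lambda(\ell+1)+T\Lambda^2\big).$$
The output has rank at most $r_0+T=O(k^4\alpha^{-2}\log^6N)$.

### D.1 Correctness Proof

We (i) analyze the iteration, (ii) find the scaling, (iii) estimate the gradient, and (iv) combine the phases.

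**Step (i): the iteration.** The next lemma holds for every integer $r\ge1$ and every $\theta\in(0,1]$, with $T=\lceil32r^2/\theta^2\rceil$.

**Lemma 14.** *Fix a scaling of $R$. Suppose that the unit vectors in (1) satisfy $x_t^{\mathsf T}G(X_t)y_t\ge\|G(X_t)\|_2-\theta/r$ for every $t$. Then*
$$\|R-\mathcal K(X_T)\|_1\le\Delta_r(R)+4\theta P .$$

*Proof.* Let $\mathcal K(X^*)$ be a best rank-$r$ approximation of $R$. By Lemma 12, its row and column norms are at most $2P\mu_i$ and $2P\nu_j$. Lemma 11 gives $\|X^*\|_2\le2$, so $\|X^*\|_*\le2r$.

Since $|z|-\theta/2\le H(z)\le|z|$, every $X$ satisfies
$$PF(X)\le\|R-\mathcal K(X)\|_1\le PF(X)+\theta P/2 .\tag{3}$$
The function $F$ is convex, and its gradient is $(1/\theta)$-Lipschitz in the Frobenius norm.

Put $G_t=G(X_t)$, $V_t=2rx_ty_t^{\mathsf T}$ and $\eta_t=2/(t+2)$. Both $V_t$ and $X_t$ have nuclear norm at most $2r$, so $\|V_t-X_t\|_F\le4r$. Therefore
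$$F(X_{t+1})\le F(X_t)-\eta_t\langle G_t,V_t-X_t\rangle+8r^2\eta_t^2/\theta .$$
By hypothesis, $\langle G_t,V_t\rangle\ge2r\|G_t\|_2-2\theta\ge\langle G_t,X^*\rangle-2\theta$. By convexity, $\langle G_t,X^*-X_t\rangle\ge F(X_t)-F(X^*)$. So $d_t=F(X_t)-F(X^*)-2\theta$ satisfies
$$d_{t+1}\le(1-\eta_t)d_t+8r^2\eta_t^2/\theta .$$
Since $\eta_0=1$, induction gives $d_t\le32r^2/(\theta(t+2))$ for $t\ge1$. Thus $F(X_T)\le F(X^*)+3\theta$, and (3) completes the proof. $\square$

**Step (ii): the scaling.** From now on, $L$ is a known matrix that is independent of the sketches being read. For a counter $c$, let $c_L$ be the value it would have on input $L$. By linearity, $c-c_L$ is its value on $R=A-L$.

**Lemma 15** (weight sketches). *From $2S\Lambda(\ell+1)$ block sketches one can compute $P$ and powers of two $\mu_i,\nu_j\in[1/4N,1]$ that always satisfy*
$$\sum_i\mu_i\le1,\qquad\sum_j\nu_j\le1,\qquad P\mu_i\ge\Gamma,\qquad P\nu_j\ge\Gamma.$$
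*If $\|R\|_1\le2^\ell\Gamma$, then with probability at least $1-N\Lambda(\ell+1)\beta$ they form a scaling of $R$ with*
$$P\le192\Lambda(\|R\|_1+N\Gamma).$$

*Proof.* For each $D\in\{1,2,\dots,2^{\Lambda-1}\}$ that is a power of two, and each threshold $\tau\in\{\Gamma,2\Gamma,4\Gamma,\dots,2^\ell\Gamma\}$, keep $S$ block sketches of modulus $D$. Each has independent random signs $\sigma_j$ and one counter per row:
$$c=\sum_{j:\,h'(j)=h(i)}\sigma_jA_{ij}.$$
Read this counter through $\min(1,D|c-c_L|/\tau)$ and average the $S$ readings. Do the same for the columns. By Fact 6 for scalars, all averages are within $1/12$ of their means with the stated probability. Assume this holds.

Say that $\tau$ *fires* for row $i$ if its average is at least $1/6$ for some $D$. Let $\tau_i$ be the largest threshold that fires, or $\Gamma$ if none does. Put $a_i=2\Lambda\tau_i$ and $\rho=\|R_{i:}\|_1$.

Since $\mathbb E|c-c_L|\le\rho/D$, every mean is at most $\rho/\tau$. So a threshold can fire only if $\tau\le12\rho$. This gives $a_i\le24\Lambda\rho+2\Lambda\Gamma$.

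For the other direction, let $z_1\ge\dots\ge z_n$ be the absolute values in row $i$ of $R$. Then $\rho\le\sum_DDz_D$, summed over powers of two $D\le n$. So $Dz_D\ge\rho/\Lambda$ for some $D$.

For this $D$, one of the $D$ largest entries is kept with probability at least $1/2$. Given that, its random sign makes $|c-c_L|\ge z_D$ with probability at least $1/2$. Hence every $\tau\le\rho/\Lambda$ has mean at least $1/4$ and fires. If $\rho>2\Lambda\Gamma$, some threshold lies in $(\rho/2\Lambda,\rho/\Lambda]$, so $a_i\ge\rho$. Otherwise $a_i\ge2\Lambda\Gamma\ge\rho$.

Define $a'_j$ for the columns in the same way, and let $P=4(\sum_ia_i+\sum_ja'_j)$. Let $\mu_i$ be the smallest power of two that is at least $\max(a_i/P,1/4N)$, and define $\nu_j$ likewise. Then $\sum_i\mu_i\le2(\frac14+\frac14)=1$ and $P\mu_i\ge a_i\ge\Gamma$, whatever the readings were. The remaining claims follow from the bounds on $a_i$ and $a'_j$. $\square$

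**Step (iii): the gradient.** We first show that a random rectangle can stand in for one entry.

**Lemma 16.** *Fix a scaling of $R$, an entry $(i,j)$, and $0<\zeta\le1$. Let $I\ni i$ and $J\ni j$ be independent random sets. Suppose that every other row lies in $I$ with probability $\zeta\mu_i$, and every other column lies in $J$ with probability $\zeta\nu_j$.*

*Let $\chi$ indicate that $I$ has no other row of weight $\mu_i$ and $J$ has no other column of weight $\nu_j$. Let $R(I,J)$ be the sum of $R$ over $I\times J$. Then for every real $t$,*
$$\left|\mathbb E\Big[\chi\,\psi\Big(\frac{R(I,J)}{w_{ij}}-t\Big)\Big]-\psi\Big(\frac{R_{ij}}{w_{ij}}-t\Big)\right|\le\frac{5\zeta}\theta .$$

*Proof.* At most $1/\mu_i$ rows have weight $\mu_i$, and similarly for columns. So $\Pr[\chi=0]\le2\zeta$. Also, since $\|R\|_1\le P$,
$$\mathbb E|R(I,J)-R_{ij}|\le\zeta\nu_j\|R_{i:}\|_1+\zeta\mu_i\|R_{:j}\|_1+\zeta^2\mu_i\nu_j\|R\|_1\le3\zeta w_{ij}.$$
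Now use that $|\psi|\le1$ and that $\psi$ is $(1/\theta)$-Lipschitz. $\square$

**Lemma 17** (gradient sketches). *There is a family of at most $S\Lambda^2$ block sketches with the following property. For any fixed dyadic scaling of $R$ and any fixed $X$, reading them gives $\widehat G$ such that $\|\widehat G-G(X)\|_2\le\theta/(3r)$ with probability at least $1-\Lambda^2\beta$.*

*Proof.* For each possible pair of weights $(\mu,\nu)$, set
$$M=\frac1{\lambda\mu},\qquad M'=\frac1{\lambda\nu},\qquad D=\min(M,M').$$
Keep $S$ independent copies of the following sketch. Draw uniformly random maps $f:[m]\to\mathbb Z_M$ and $f':[n]\to\mathbb Z_{M'}$. For each $(u,v)$ with $u\equiv v\pmod D$, a counter holds the sum of $A$ over $f^{-1}(u)\times f'^{-1}(v)$. Since $D$ divides $M$ and $M'$, this is a block sketch of modulus $D$. It has $\max(M,M')\le4N/\lambda$ counters.

Call an entry $(i,j)$ with $(\mu_i,\nu_j)=(\mu,\nu)$ *isolated* if it is kept and its rectangle contains no other row of weight $\mu$ and no other column of weight $\nu$. Each counter has at most one isolated entry. Read that counter through
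$$c\mapsto\psi\Big(\frac{c-c_L}{w_{ij}}-\frac{X_{ij}}{\sqrt{\mu\nu}}\Big),$$
obtaining $\xi$, and put $Y_{ij}=D\sqrt{\mu\nu}\,\xi$. All other entries of $Y$ are zero. Let $\widehat G$ be the sum, over $(\mu,\nu)$, of the average of the $S$ matrices $Y$.

*Bias.* An entry is kept with probability $1/D$. Condition on $f(i)$ and $f'(j)$ and apply Lemma 16 with $\zeta=\lambda$. This gives
$$|\mathbb E\widehat G_{ij}-G(X)_{ij}|\le(5\lambda/\theta)\sqrt{\mu_i\nu_j},$$
so $\|\mathbb E\widehat G-G(X)\|_F\le5\lambda/\theta$.

*Deviation.* By symmetry assume $M\ge M'=D$. Each row of $Y$ has at most one nonzero entry, and each column has at most $M/M'$. By Lemma 11,
$$\|Y\|_2\le\sqrt{M/M'}\cdot M'\sqrt{\mu\nu}/\varepsilon_0=1/(\lambda\varepsilon_0).$$
Apply Fact 6 with $C=2/(\lambda\varepsilon_0)$. Each average is within $\lambda/\Lambda^2$ of its mean with probability at least $1-\beta$.

The total error is at most $5\lambda/\theta+\lambda\le6\lambda/\theta\le\theta/(3r)$. $\square$

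On this event $\|\widehat G\|_2\le2$, because $\|G(X)\|_F\le1$. Fact 7 with $\eta=\theta/(6r)$ gives unit vectors with $x^{\mathsf T}\widehat Gy\ge\|\widehat G\|_2-\theta/(3r)$. These satisfy the hypothesis of Lemma 14.

**Step (iv): the phases.** Let $e_s=\|A-B_s\|_1$. We prove by induction that
$$e_s\le(1+\alpha)\Delta_k+N\Gamma+2^{b-s},\tag{4}$$
provided that none of the randomized steps fails. This holds for $s=0$.

In phase $s$ we have $\Delta_k(B_{s-1})\le e_{s-1}+\Delta_k$. So Lemma 13 gives
$$\|R\|_1\le e_{s-1}+\kappa(e_{s-1}+\Delta_k)\le2\kappa(e_{s-1}+\Delta_k).$$
By (4) and $\Delta_k\le2^b$, this is at most $2\kappa(4\cdot2^b+N\Gamma)\le2^\ell\Gamma$. Lemma 15 therefore applies, and our choice of $\theta$ gives
$$4\theta P\le\frac\alpha4(e_{s-1}+\Delta_k)+\frac{N\Gamma}8 .\tag{5}$$

Since $L$ has rank at most $r_0$, we have $\Delta_r(R)\le\Delta_k$. Lemma 14 gives $e_s\le\Delta_k+4\theta P$, and (5) then gives (4). At $s=b$ the error is at most $(1+\alpha)\Delta_k+2N\Gamma$.

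Each family of sketches is independent of everything computed before it is read, so the lemmas apply conditionally on the past. By the choice of $\beta$, all failure probabilities sum to at most $1/20$. This proves part 2.

### D.2 Privacy Proof

**Lemma 18.** *Suppose that an algorithm keeps at most $\Gamma$ independent sketches, either all block sketches or all probes. Suppose that it accesses $A$ only by reading counters, each at most once, and that a counter of modulus $D$ is read through a $(D/\Gamma)$-Lipschitz function. These functions may depend on the sketches' random choices, on the algorithm's own coins, and on earlier readings.*

*Then the random choices, the coins and the readings are jointly $(\varepsilon,\delta)$-differentially private.*

*Proof.* Fix neighbors $A,A'$ and let $E=A-A'$. For a sketch $s$ and an entry $e$, put $z_{s,e}=\min(1,D_s|E_e|/\Gamma)$. Then
$$\sum_{s,e}z_{s,e}/D_s\le1.\tag{6}$$

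First consider block sketches, and let
$$Z=\sum_{s,e}z_{s,e}\,\mathbf 1[s\text{ keeps }e].$$
Condition on the random choices and the coins, and fix a sequence of readings. This fixes the function $\varphi$ used for each counter. If the counter has values $c,c'$ on $A,A'$, then
$$|\varphi(c)-\varphi(c')|\le2\min\Big(1,\sum_{e\text{ in the counter}}z_{s,e}\Big).$$
The functions $x\mapsto\ln(1\pm\varepsilon_0x)$ are $2\varepsilon_0$-Lipschitz on $[-1,1]$. So the log-likelihood ratio of the entire sequence is at most $4\varepsilon_0Z$.

It remains to bound $Z$. Expand $\mathbb EZ^{t+1}$ over tuples of pairs $(s,e)$, and fix the first $t$ pairs. They involve at most $t$ row labels and $t$ column labels. At most $t^2$ choices of the last pair use only these labels. Every other choice has a fresh label, so it is kept with conditional probability $1/D_s$. By (6),
$$\mathbb EZ^{t+1}\le(t^2+1)\,\mathbb EZ^t .$$
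Hence $\mathbb EZ^q\le q^{2q}$, and $\Pr[Z>3q^2]\le3^{-q}\le\delta$. Outside this event, the log-likelihood ratio is at most $12\varepsilon_0q^2=\varepsilon$.

For probes, use instead
$$Z=\sum_s\min\Big(1,\sum_{e\text{ kept by }s}z_{s,e}\Big).$$
Its terms are independent, lie in $[0,1]$, and have total mean at most $1$. So $\mathbb EZ^{t+1}\le(t+1)\mathbb EZ^t$, and the same conclusion follows. $\square$

Our algorithm keeps at most $\Gamma$ block sketches and reads each counter at most once. A weight counter is read with Lipschitz constant $D/\tau\le D/\Gamma$. A gradient counter is read with Lipschitz constant
$$\frac1{\theta P\mu\nu}=\frac{D\lambda}{\theta P\min(\mu,\nu)}\le\frac D\Gamma .$$
Here we used $\lambda\le\theta$ and the unconditional bounds in Lemma 15. Lemma 18 now proves part 1.

### D.3 Space and Time

Each sketch, including its explicitly stored labels, takes $O(N/\lambda)$ words. An update changes at most one counter per sketch.

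Every counter is a signed sum over a rectangle. For a rank-one matrix, this sum is a product of two one-dimensional sums. So all values $c_L$ of one sketch take time $O(r_0N/\lambda)$. A needed entry of $X_t$ takes time $O(T)$.

The matrix $\widehat G$ has at most $N\Gamma$ nonzero entries, so the power method takes time $N\Xi$. So does Lemma 13, because $B_{s-1}$ has inner dimension at most $r_0+T$. This proves parts 3 and 4. $\square$

## Appendix E. Factorization of Rank $k$

This appendix proves Theorem 2. Run the algorithm of Figure 1 and retain $L$ and the scaling of $R=A-L$ from its last phase. In parallel, keep at most $\Gamma'\le N\Xi$ probes, described below. Replace $P$ by $\max(P,\Gamma')$, which preserves the scaling property. By (4) and (5), with probability at least $19/20$ the scaling is valid and
$$\theta P\le\alpha\Delta_k+N\Gamma+\Gamma'.\tag{7}$$

For a candidate $X$ of rank at most $k$, put $K=X-L$, $z_{ij}=K_{ij}/w_{ij}$ and $\rho_{ij}=R_{ij}/w_{ij}$. Let $\bar z_{ij}$ be $z_{ij}$ clipped to $[-W,W]$, where $W=r/\theta^3$. Define
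$$C(X)=\sum_{ij}w_{ij}|z_{ij}-\bar z_{ij}|,\qquad\Phi(X)=\sum_{ij}\mu_i\nu_j\int_0^{\bar z_{ij}}\psi(\rho_{ij}-t)\,dt .$$
Computing $C(X)$ requires no further access to $A$.

**Claim 19.** *The quantity $\|R\|_1+C(X)-P\Phi(X)$ differs from $\|A-X\|_1$ by at most $4\theta\|A-X\|_1+7\theta P$.*

*Proof.* Each integral equals $H(\rho)-H(\rho-\bar z)$, which is within $\theta/2$ of $|\rho|-|\rho-\bar z|$. These differences contribute at most $\theta P/2$.

The remaining error is the sum over entries of
$$w\,\big(|\rho-\bar z|+|z-\bar z|-|\rho-z|\big).$$
This term vanishes unless $|z|>W$, and it always lies in $[0,\,2w\min(|\rho|,|z|)]$.

Call row $i$ *heavy* if $\|K_{i:}\|_1>P\mu_i/\theta$, and define heavy columns likewise. The entries of $R$ in heavy rows and columns have total absolute value at most $2\theta\|K\|_1$. So they contribute at most $4\theta\|K\|_1$.

On the remaining submatrix, Lemma 11 shows that the matrix with entries $\sqrt{\mu_i\nu_j}\,z_{ij}$ has spectral norm at most $1/\theta$. Its rank is at most $r$, so $\sum\mu_i\nu_jz_{ij}^2\le r/\theta^2$ there. These entries contribute at most $2Pr/(\theta^2W)=2\theta P$.

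Finally, $\|K\|_1\le\|A-X\|_1+P$. $\square$

**Estimating $\Phi$.** Let $\zeta$ be the largest power of two that is at most $\theta^2/(5W)$. For each pair of weights $(\mu,\nu)$ keep $S'$ independent probes, and put $\Gamma'=\Lambda^2S'$.

A probe sums $A$ over a rectangle $I\times J$. Rows are included at rate $\zeta\mu$ and columns at rate $\zeta\nu$, using two independent pairwise independent hash functions. It takes $O(1)$ words and has modulus $D=1/(\zeta^2\mu\nu)$.

Suppose that the rectangle has exactly one row $i$ of weight $\mu$ and exactly one column $j$ of weight $\nu$. Draw $t$ uniformly from $[-W,W]$ and read the counter through $\psi((c-c_L)/w_{ij}-t)$, obtaining $\xi$. Set
$$Y(X)=2W\zeta^{-2}\,\xi\,\big(\mathbf 1[t<z_{ij}]-\mathbf 1[t<0]\big).$$
Otherwise set $Y(X)=0$. Let $\widehat\Phi(X)$ be the sum, over $(\mu,\nu)$, of the average of the $S'$ values $Y(X)$.

An entry of weights $(\mu,\nu)$ lies in the rectangle with probability $\zeta^2\mu\nu$. Conditioning on this and applying Lemma 16 gives
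$$|\mathbb E\widehat\Phi(X)-\Phi(X)|\le5\zeta W/\theta\le\theta .$$

Write $X=UV^{\mathsf T}$. Each indicator $\mathbf 1[t<z_{ij}]$ is determined by the sign of a quadratic polynomial in the $kN$ entries of $U$ and $V$. Also $|Y(X)|\le2W/(\zeta^2\varepsilon_0)$. By Fact 10, some $S'\le N\Xi$ makes the expected largest deviation of each average at most $\theta/(20\Lambda^2)$. By Markov's inequality, with probability at least $19/20$,
$$|\widehat\Phi(X)-\Phi(X)|\le2\theta\quad\text{for all $X$ of rank at most $k$.}$$

**Correctness.** Output a matrix $\widehat X$ of rank at most $k$ that minimizes $C(X)-P\widehat\Phi(X)$ to within $\theta P$. Comparing it with an optimal matrix through Claim 19 gives
$$(1-4\theta)\|A-\widehat X\|_1\le(1+4\theta)\Delta_k+19\theta P .$$
By (7), the error is at most $(1+O(\alpha))\Delta_k+N\Xi$.

**Privacy.** Each probe is read with Lipschitz constant $1/(\theta w_{ij})=\zeta^2D/(\theta P)\le D/\Gamma'$. Lemma 18 applies with $\Gamma'$ in place of $\Gamma$. By composition, the whole algorithm is $(2\varepsilon,2\delta)$-differentially private. Rescaling $\alpha,\varepsilon,\delta$ by constants proves Theorem 2. $\square$

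## Appendix F. General Losses

This appendix proves Theorem 5.

**The $\ell_1$ loss.** Mahankali and Woodruff [MW21] give a polynomial-time algorithm that finds $L$ of rank $r_0=\widetilde O(k)$ with $\|A-L\|_1\le\kappa\Delta_k$, where $\kappa=\widetilde O(\sqrt k)$. Its success probability can be amplified by repetition.

Let $R=A-L$ and discard its zero rows and columns. Take $P=\|R\|_1$, $\mu_i=\|R_{i:}\|_1/P$ and $\nu_j=\|R_{:j}\|_1/P$. Run (1) with exact gradients, $r=k+r_0$ and $\theta=\alpha/(4\kappa)$. By Lemma 14, the matrix $L+\mathcal K(X_T)$ has error at most $(1+\alpha)\Delta_k$. Its rank is at most $r_0+T=\widetilde O(k^3/\alpha^2)$.

**Any loss of degree $p$.** Write $\Delta=\Delta_k^g(A)$. Lemma 13 gives $L$ of rank $r_0=O(k\Lambda)$ with $g(R)\le\kappa\Delta$, where $R=A-L$ and $\kappa=O(k^p\Lambda)$. We may assume $R\ne0$.

Put $r=k+r_0$ and $P=4g(R)$. Let $\mu_i$ be the smallest power of two that is at least $\max(g(R_{i:})/P,1/4N)$, and define $\nu_j$ likewise. Both families sum to at most $1$. In this appendix, set
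$$w_{ij}=g^{-1}(P\mu_i\nu_j),$$
so that $\sum_{ij}g(w_{ij})\le P$. The weights split the matrix into at most $\Lambda^2$ blocks. On each block, $\mu,\nu,w$ are constant.

Let $K$ be an optimal rank-$r$ approximation of $R$, so $g(R-K)\le\Delta$. Fix a block. It has at most $1/\mu$ rows and $1/\nu$ columns. Convexity gives
$$|x|/w\le1+g(x)/(P\mu\nu).$$
By Lemma 12, this block of $K/w$ therefore has row $\ell_1$ norms at most $C/\nu$ and column $\ell_1$ norms at most $C/\mu$, where $C=1+2^p$.

By Lemma 11, its spectral norm is at most $C/\sqrt{\mu\nu}$. Its rank is at most $r$, so its singular value decomposition gives vectors with
$$K_{ij}/w=\langle x_i,y_j\rangle,\qquad\mu\sum_i\|x_i\|_2^2\le Cr,\qquad\nu\sum_j\|y_j\|_2^2\le Cr .$$

Fix $\eta\in(0,1/2]$ and put $W=2Cr\Lambda^2/\eta$. Zero every row and column of $K$ whose vector has squared length above $W$ in some block. Their total weight is at most $2Cr\Lambda^2/W=\eta$. The entries of $R$ on them have loss at most $\eta P$, so $g(R-K)$ increases by at most $\eta P$.

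Now consider the following convex program. Minimize $g(R-K')$, subject to each block of $K'/w$ being the off-diagonal block of a positive semidefinite matrix with diagonal entries at most $W$. We have just shown that its value is at most $\Delta+\eta P$. On the feasible set the objective is $O(W^pP)$, so the ellipsoid method finds a solution of value at most $\Delta+2\eta P$ in polynomial time.

Apply Fact 9 to the Gram vectors of all the blocks. This yields $K''$ of rank $O(\Lambda^3W^2/\eta^2)$ with $|K''_{ij}-K'_{ij}|\le\eta w_{ij}$ for all $i,j$. By (2),
$$g(R-K'')\le(1-\eta)^{1-p}(\Delta+2\eta P)+\eta P\le\big(1+O(\eta\kappa)\big)\Delta .$$
Take $\eta$ to be a small constant times $\alpha/\kappa$, and output $L+K''$. $\square$

## Appendix G. Lower Bounds

This appendix proves Theorem 3. Assume $m\le n$. Fill the first $k$ rows of $A$ with independent uniform entries from $\{0,t\}$ and the other rows with zeros. Then $\Delta_k=0$. When the algorithm succeeds, rounding its output recovers all but at most $2\gamma/t$ of these $kn$ entries.

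For the error bound, take $t=\lfloor1/\varepsilon\rfloor$. By group privacy, changing one entry between $0$ and $t$ gives $(1,e/100)$-indistinguishable outputs. So each entry is guessed wrongly with probability at least $(1-e/100)/(1+e)>0.26$. Hence
$$0.26\,kn\le2\gamma/t+0.1\,kn .$$
Since $t\ge1/(2\varepsilon)$ and $n\ge N/2$, this gives $\gamma\ge kN/(50\varepsilon)$.

For the space bound, take $t>2\gamma$, so that a successful run determines $A$ exactly. For some fixing of the algorithm's coins, at least $0.9\cdot2^{kn}$ inputs lead to distinct memory states. $\square$
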